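\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{cl}{Claim}
\newtheorem{Thm}{Theorem}
\renewcommand{\theThm}{\Alph{Thm}}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{rem}{Remark}
\newcommand{\IR}{{\mathbb R}}
\newcommand{\IS}{{\mathbb S}}
\newcommand{\BMO}{\operatorname{BMO}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title{On quasisymmetry of mappings which preserve BMO}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Bounded mean oscillation, composition operator, quasiconformal mapping, quasisymmetry, linear local connectedness}

\begin{abstract}
Suppose that $f$ is a homeomorphism of $\IR^n$, $n\geq 2$, and that $u\mapsto u\circ f$ is bounded on BMO. We prove that $f$ is quasiconformal. Thus the converse part of Reimann's theorem from 1974 needs no differentiability, no absolute continuity on lines and no hypothesis on $f^{-1}$. More generally, a homeomorphism between complete doubling metric measure spaces, with linearly locally connected target, preserves BMO if and only if it is quasisymmetric and satisfies an $A_\infty$ condition. In Euclidean domains even continuity is superfluous: a measurable injection which preserves BMO agrees almost everywhere with a quasiconformal mapping.
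\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec-1}

The space BMO of John and Nirenberg is invariant under translations and dilations, and Reimann \cite{Re} discovered that it is invariant under all quasiconformal mappings. This paper concerns the opposite direction. Following \cite{Go,KKMS}, we call a measurable mapping $f$ a {\it BMO-map} if preimages of null sets are null and $u\mapsto u\circ f$ is bounded with respect to the BMO norms; see Definition \ref{def-bmo}. Our starting point is the following result.

\begin{Thm}[\cite{Re}]\label{ThmA}
Let $f$ be a sense-preserving homeomorphism of $\IR^n$, $n\geq2$. If $f$ is quasiconformal, then $f$ and $f^{-1}$ are BMO-maps. The converse holds provided that $f$ is absolutely continuous on lines and differentiable almost everywhere.
\end{Thm}

The proviso already contains the regularity part of the analytic definition of quasiconformality. Astala dispensed with it by assuming the invariance of BMO on every subdomain.

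\begin{Thm}[\cite{As}]\label{ThmB}
Let $f:\,D\to D'$ be a sense-preserving homeomorphism between domains in $\IR^n$, $n\geq2$. Suppose that for every subdomain $G\subset D$, composition with $f$ is an isomorphism of $\BMO(f(G))$ onto $\BMO(G)$, with bounds independent of $G$. Then $f$ is quasiconformal.
\end{Thm}

On the line, Jones \cite{Jo} showed that an increasing homeomorphism is a BMO-map exactly when it is locally absolutely continuous with derivative in $A_\infty$. Gotoh \cite{Go} characterized BMO-maps of Euclidean spaces by a condition on the joint density of pairs of sets, and Kinnunen, Korte, Marola and Shanmugalingam \cite{KKMS} carried this over to doubling metric measure spaces. Korte, Marola and Saari \cite{KMS} used the density condition to extend Theorem \ref{ThmA} to Carnot groups, again for mappings which are differentiable almost everywhere.

These results leave the basic question: {\it is every homeomorphism which is a BMO-map quasiconformal?} To the best of our knowledge it has remained open, even in the plane. We answer it in the affirmative. The answer does not depend on any differentiable structure or Poincar\'e inequality.

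\begin{thm}\label{thm1}
Suppose that $(X,\mu)$ and $(Y,\nu)$ are complete doubling metric measure spaces, that $Y$ is $b$-$LLC$, and that $f:\,X\to Y$ is a homeomorphism. Then the following statements are equivalent.
\begin{enumerate}
\item $f$ is an $M$-BMO-map;
\item $f$ is $\eta$-quasisymmetric, and there are $L\geq1$ and $\alpha>0$ such that
\begin{equation}\label{Ainf}
\frac{\mu(F)}{\mu(B)}\leq L\Big(\frac{\nu(f(F))}{\nu(f(B))}\Big)^{\alpha}
\end{equation}
for every ball $B\subset X$ and every Borel set $F\subset B$.
\end{enumerate}
If $Y$ is unbounded, then $M$ and $(\eta,L,\alpha)$ depend only on each other, on $b$ and on the doubling constants. If $Y$ is bounded, then $\eta$ and $L$ depend also on a number $\tau>0$ such that
\begin{equation}\label{tau}
\mu\big(f^{-1}(B(y,\tau\diam Y))\big)<\tfrac12\mu(X)\quad\mbox{for all } y\in Y.
\end{equation}
\end{thm}

\begin{cor}\label{cor1}
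Let $X$ be $\IR^n$ with $n\geq2$ or, more generally, a Carnot group other than $\IR$. A homeomorphism of $X$ is a BMO-map if and only if it is quasiconformal. In particular, if a homeomorphism of $X$ is a BMO-map, then so is its inverse.
\end{cor}

\begin{rem}
The $LLC$ hypothesis cannot be omitted. Let $f(t)=(|t|,0)$ for $t\leq0$ and $f(t)=(t,\min\{t,t^2\})$ for $t\geq0$. Give $Y=f(\IR)$ the Euclidean metric and the image $\nu$ of Lebesgue measure. Balls of radius $r$ in $Y$ have measure comparable to $r$ and $f$ is Lipschitz, so $f$ is a BMO-map. It is not quasisymmetric, because $|f(t)-f(0)|\geq t$ and $|f(t)-f(-t)|=t^2$ for $0<t<1$.
\end{rem}

In Euclidean spaces we can go further. The next result holds in every domain, and it assumes neither continuity nor anything about the image.

\begin{thm}\label{thm2}
Suppose that $D$ is a domain in $\IR^n$, $n\geq2$, and that $f:\,D\to\IR^n$ is a measurable $M$-BMO-map which is injective outside a null set. Then $f$ agrees almost everywhere with a $K$-quasiconformal embedding of $D$ into $\IR^n\cup\{\infty\}$, possibly sense-reversing, where $K$ depends only on $n$ and $M$.
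\end{thm}

Restriction to a domain does not increase the BMO norm, and quasiconformal mappings between domains preserve BMO \cite{RR}. Hence Theorem \ref{thm2} reduces the two-sided inequalities on all subdomains in Theorem \ref{ThmB} to a single one-sided inequality.

\begin{cor}\label{cor2}
A homeomorphism $f:\,D\to D'$ between domains in $\IR^n$, $n\geq2$, induces a bounded composition operator from $\BMO(D')$ to $\BMO(D)$ if and only if it is quasiconformal.
\end{cor}

The method comes from the work of Huang, Ponnusamy, Rasila and Wang on Heinonen's quasisymmetry problem. In \cite[Lemma 2]{HPRW} they place disjoint balls along an arc, use the conformal modulus to show that the image of each ball occupies a definite volume, and bound the number of balls by the volume available. We have no modulus inequality, since quasiconformality is what we want to prove. Instead, the volume bound comes from the John--Nirenberg inequality and the test functions of Coifman and Rochberg \cite{CR}; this step is close to Gotoh's density condition. We also have no weak quasisymmetry with which to locate the images. For this reason the chain of balls is replaced by a binary tree of balls, and we average over its branches. The averaging is the familiar lower bound for capacity on a tree; compare \cite{BP}. The passage from an estimate on continua to quasisymmetry follows the pattern of Heinonen and Koskela \cite{HK}.

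Section \ref{sec-2} contains the definitions and the known results that we use. Theorem \ref{thm1} and Corollary \ref{cor1} are proved in Section \ref{sec-3}, and Theorem \ref{thm2} in Section \ref{sec-4}.

\section{Preliminaries}\label{sec-2}

\subsection{Notation}
Distance in any metric space is written $|x-y|$. A ball $B=B(x,r)$ is open and comes with a specified center and radius, and $tB=B(x,tr)$. The letter $C$ denotes constants which depend only on the data of the statement being proved. Their values may change from one occurrence to the next.

A {\it doubling metric measure space} $(Y,\nu)$ is a metric space with at least two points and a Borel regular measure such that $0<\nu(2B)\leq C\nu(B)<\infty$ for all balls $B$. We use the following standard facts; see \cite[Chapter 3]{BB} and \cite[Chapters 1 and 2]{He}. The Lebesgue density theorem holds, and the uncentered maximal operator $\mathcal M$ is of weak type $(1,1)$. Every ball of radius $r$ is covered by $C$ balls of radius $r/2$, that is, $Y$ is a doubling metric space. If $Y$ is complete, then closed bounded sets are compact. There is $q>0$ such that
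\begin{equation}\label{doub}
\nu(B(z,s))\geq C^{-1}(s/r)^q\,\nu(B(y,r))\quad\mbox{for } z\in B(y,r),\ 0<s\leq r.
\end{equation}
If $Y$ is connected, then there is also $\kappa>0$ such that
\begin{equation}\label{rev}
\nu(B(y,s))\leq C(s/r)^\kappa\,\nu(B(y,r))\quad\mbox{for } 0<s\leq r\leq 6\diam Y.
\end{equation}
In particular, points are then null sets.

\subsection{Linear local connectedness and quasisymmetric mappings}

\begin{defn}
A metric space $Y$ is {\it $b$-$LLC$}, where $b\geq1$, if the following hold for all $y\in Y$ and $r>0$.
\begin{enumerate}
\item[($LLC_1$)] Any two points of $B(y,r)$ lie in a continuum in $B(y,br)$.
\item[($LLC_2$)] Any two points of $Y\setminus B(y,r)$ lie in a continuum in $Y\setminus B(y,r/b)$.
\end{enumerate}
\end{defn}

\begin{defn}
Let $\eta$ be a homeomorphism of $[0,\infty)$. An embedding $f$ is {\it $\eta$-quasisymmetric} if $|x-a|\leq t|x-a'|$ implies $|f(x)-f(a)|\leq\eta(t)|f(x)-f(a')|$. It is {\it weakly $H$-quasisymmetric} if $|x-a|\leq|x-a'|$ implies $|f(x)-f(a)|\leq H|f(x)-f(a')|$.
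\end{defn}

The next result goes back to Tukia and V\"ais\"al\"a \cite{TV}.

\begin{Thm}[{\cite[Theorem 10.19]{He}}]\label{ThmC}
A weakly $H$-quasisymmetric embedding of a connected doubling metric space into a doubling metric space is $\eta$-quasisymmetric, where $\eta$ depends only on $H$ and the doubling constants.
\end{Thm}

\subsection{Functions of bounded mean oscillation}
For a locally integrable function $v$ on $(X,\mu)$, let $v_B$ be its mean over $B$, and put
$$\|v\|_*=\sup_B\frac1{\mu(B)}\int_B|v-v_B|\,d\mu .$$
Then $\BMO(X)=\{v:\,\|v\|_*<\infty\}$. For a domain $D\subset\IR^n$ we use Lebesgue measure and the Euclidean balls contained in $D$.

\begin{defn}\label{def-bmo}
A measurable mapping $f$ from $X$, or from $D$, into $Y$ is an {\it $M$-BMO-map} if preimages of null sets are null and $\|u\circ f\|_*\leq M\|u\|_*$ for all $u\in\BMO(Y)$.
\end{defn}

Every ball in $X$ is called {\it admissible}. A ball $B$ in $D$ is admissible if $5B\subset D$. We need the John--Nirenberg inequality in the following form.

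\begin{Thm}[{\cite[Theorem 3.20]{BB}}]\label{ThmD}
There is $C$, depending only on the doubling constant, such that if $\|v\|_*\leq1$, $B$ is admissible and $t>0$, then
$$\mu(\{x\in B:\,|v(x)-v_B|>t\})\leq Ce^{-t/C}\mu(B).$$
\end{Thm}

The following test functions are well known; the second family is from \cite{CR}.

\begin{lem}\label{lem1}
Let $(Y,\nu)$ be a connected doubling metric measure space. If $y\in Y$ and $E\subset Y$ is a Borel set with $0<\nu(E)<\infty$, then
$$\big\|\log|\cdot-y|\big\|_*\leq C\quad\mbox{and}\quad\|\log\mathcal M\chi_E\|_*\leq C.$$
\end{lem}

\begin{proof}
Let $B=B(z,r)$. We may assume that $r\leq2\diam Y$. If $|z-y|\geq2r$, then $\log|\cdot-y|$ varies by at most $\log3$ on $B$. Otherwise $B\subset B(y,3r)$, and by \eqref{doub} and \eqref{rev} the nonnegative function $\log(3r/|\cdot-y|)$ has mean at most $C$ over $B$.

Next, put $m=\inf_B\mathcal M\chi_E>0$. A ball $B'$ which meets both $B$ and $Y\setminus3B$ satisfies $B\subset3B'$. Hence $\mathcal M\chi_{E\setminus3B}\leq Cm$ on $B$. Since $\nu(E\cap3B)\leq m\,\nu(3B)$, the weak type inequality for $\chi_{E\cap 3B}$ now gives
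$$\nu(B\cap\{\mathcal M\chi_E>tm\})\leq C\nu(B)/t\quad\mbox{for } t\geq1.$$
So the nonnegative function $\log(\mathcal M\chi_E/m)$ has mean at most $C$ over $B$.
\end{proof}

\subsection{Sobolev and quasiregular mappings}
Let $\IS^n\subset\IR^{n+1}$ be the oriented unit sphere with its surface measure $\mathcal H^n$. For $g\in W^{1,n}_{\rm loc}(D,\IS^n)$, we write $J_g$ for the Jacobian.

\begin{Thm}[\cite{Ha}]\label{ThmE}
Let $g\in W^{1,n}_{\rm loc}(D,\IS^n)$. There is a Borel set $D_1$ of full measure in $D$ such that for every Borel function $h\geq0$,
$$\int_Dh\,|J_g|\,dx=\int_{\IS^n}\sum_{x\in D_1\cap g^{-1}(p)}h(x)\,d\mathcal H^n(p).$$
\end{Thm}

\begin{Thm}[Reshetnyak; see {\cite[Section I.4]{Ri}}]\label{ThmF}
Let $g\in W^{1,n}_{\rm loc}(D,\IS^n)$, $n\geq 2$, be continuous and nonconstant, with $|Dg|^n\leq KJ_g$ almost everywhere. Then $g$ is open and maps null sets to null sets.
\end{Thm}

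\section{Volume estimates and quasisymmetry}\label{sec-3}

Two lemmas precede the proof of Theorem \ref{thm1}. The first will also be used in Section \ref{sec-4}. For this reason we assume for now only that $Y$ is a complete connected doubling metric measure space and that $f$ is an $M$-BMO-map from $X$, or from $D$, into $Y$.

For an admissible ball $B$, define a probability measure on $Y$ by
$$\omega_B(E)=\frac{\mu(B\cap f^{-1}(E))}{\mu(B)}.$$
It vanishes on $\nu$-null sets, so it has no atoms. Let $\rho_0$ be the infimum of the radii of the balls of $\omega_B$-measure at least $1/2$. All such balls meet a fixed compact set of $\omega_B$-measure greater than $1/2$. Hence $\rho_0=0$ would produce an atom, and so $\rho_0>0$. Taking a radius in $(\rho_0,2\rho_0)$, we can fix a ball $B^*=B(c(B),\rho(B))$ in $Y$ such that
\begin{equation}\label{star}
\omega_B(B^*)\geq\tfrac12\quad\mbox{and}\quad\omega_B\big(B(y,\tfrac12\rho(B))\big)<\tfrac12\ \mbox{ for all } y\in Y.
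\end{equation}
For bounded $X$, the case $B=X$ shows that a number $\tau$ as in \eqref{tau} exists. For $y\in Y$ we put
$$R_y(B)=|y-c(B)|+\rho(B).$$

\begin{lem}\label{lem2}
For each $t\geq1$ there is a constant $C(t)$ with the following properties.
\begin{enumerate}
\item If $B_1\subset B_2$ are admissible and $\mu(B_2)\leq t\mu(B_1)$, then
$$\frac{\rho(B_2)}{C(t)}\leq\rho(B_1)\leq C(t)\rho(B_2),\qquad|c(B_1)-c(B_2)|\leq C(t)\rho(B_2),$$
and $C(t)^{-1}\leq R_y(B_1)/R_y(B_2)\leq C(t)$ for all $y\in Y$.
\item If $B$ is admissible and $E\subset tB^*$ is a Borel set, then
$$\omega_B(E)\leq C(t)\Big(\frac{\nu(E)}{\nu(B^*)}\Big)^\alpha .$$
\end{enumerate}
Here $\alpha>0$ depends only on $M$ and the doubling constants, and $C(t)$ depends only on these and on $t$.
\end{lem}

\begin{proof}
Let $u$ be one of the functions in Lemma \ref{lem1} or its negative, and let $v=u\circ f$. Then $\|v\|_*\leq CM$. If $v\leq a$ on at least half of $B$, then $v_B\leq a+2\|v\|_*$. Therefore Theorem \ref{ThmD} provides $A\geq1$ and $\alpha>0$ such that for all $s>0$,
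\begin{equation}\label{tail}
\omega_B(\{u\leq a\})\geq\tfrac12\quad\Longrightarrow\quad\omega_B(\{u\geq a+\log s\})\leq As^{-\alpha}.
\end{equation}
By \eqref{star}, the choices $u=\log|\cdot-c(B)|$ and $u=-\log|\cdot-y|$ give
\begin{equation}\label{tails}
\omega_B(Y\setminus sB^*)\leq As^{-\alpha}\quad\mbox{and}\quad\omega_B\Big(B\Big(y,\frac{\rho(B)}{2s}\Big)\Big)\leq As^{-\alpha}.
\end{equation}

(1) We have $\omega_{B_1}\leq t\omega_{B_2}$. Thus $\omega_{B_2}(B_1^*)\geq1/(2t)$, and the second inequality in \eqref{tails} gives $\rho(B_1)\geq\rho(B_2)/C(t)$. Choose $s$ with $tAs^{-\alpha}<1/2$. The first inequality in \eqref{tails} gives $\omega_{B_1}(sB_2^*)>1/2$. By \eqref{star}, it follows that $\rho(B_1)<2s\rho(B_2)$ and that $sB_2^*$ meets $B_1^*$. This proves the estimates for the radii and the centers. They imply
$$|R_y(B_1)-R_y(B_2)|\leq C(t)\min_{j}\rho(B_j)\leq C(t)\min_{j}R_y(B_j),$$
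which gives the last assertion.

(2) Write $\rho=\rho(B)$. The ball $tB^*$ is covered by $C(t)$ balls $B(y,\rho/4)$ with $y\in tB^*$. So we may assume that $E$ lies in one of them, and also that $\nu(E)>0$. A ball which meets both $E$ and $Y\setminus B(y,\rho/2)$ has radius at least $\rho/8$, and hence measure at least $\nu(B^*)/C(t)$. Consequently
$$\mathcal M\chi_E\leq\theta:=C(t)\frac{\nu(E)}{\nu(B^*)}\quad\mbox{on } Y\setminus B(y,\rho/2).$$
By \eqref{star}, this set has $\omega_B$-measure greater than $1/2$. On the other hand, $\mathcal M\chi_E=1$ holds $\nu$-almost everywhere on $E$, and hence $\omega_B$-almost everywhere on $E$. Applying \eqref{tail} with $u=\log\mathcal M\chi_E$, $a=\log\theta$ and $s=1/\theta$, we obtain $\omega_B(E)\leq A\theta^\alpha$.
\end{proof}

In the rest of this section, $f:\,X\to Y$ is also a homeomorphism. The set $E=f(B)\cap B^*$ has $\omega_B(E)\geq1/2$. So Lemma \ref{lem2}(2) gives the volume estimate
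\begin{equation}\label{vol}
\nu(f(B)\cap B^*)\geq C^{-1}\nu(B^*).
\end{equation}

The ball $B^*$ describes $f$ only on a portion of $B$ in the sense of measure, whereas a continuum is usually a null set. The next lemma shows that $f$ nevertheless cannot be exceptional along a whole continuum.

\begin{lem}\label{lem3}
Let $B=B(x,r)$, and let $\gamma\subset X$ be a continuum which contains $x$ and is not contained in $B$. Then for each $y\in Y$ there is $z\in\gamma$ such that
$$C^{-1}R_y(B)\leq|f(z)-y|\leq CR_y(B),$$
where $C$ depends only on $M$ and the doubling constants.
\end{lem}

\begin{proof}
We first construct a binary tree $\mathcal T$ of balls with root $B$. Suppose that $P=B(p,s)$ has been chosen, with $p\in\gamma$ and $\gamma\not\subset P$. Since $\gamma$ is connected, it has points $p_1,p_2,p_3$ with $|p_j-p|=js/4$. The balls $B(p_j,s/10)$ are pairwise disjoint and lie in $P$. None of them contains $p$, so none contains $\gamma$. The first two are the children of $P$. The third, denoted by $P^\circ$, is set aside. By construction, the balls $P^\circ$ with $P\in\mathcal T$ are pairwise disjoint.

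Let $|P|$ be the generation of $P$, with $|B|=0$. Write $R=R_y$ and
$$w(P)=\frac{\rho(P)}{R(P)}\in(0,1].$$
Let $Q$ be a child of $P$, or $Q=P^\circ$. By Lemma \ref{lem2}(1), the ratios $\rho(Q)/\rho(P)$ and $R(Q)/R(P)$ lie in $[C^{-1},C]$, and $|R(Q)-R(P)|\leq C\rho(P)$. Therefore
\begin{equation}\label{step}
\Big|\log\frac{R(Q)}{R(P)}\Big|\leq\frac{|R(Q)-R(P)|}{\min\{R(P),R(Q)\}}\leq C_1w(P).
\end{equation}

\begin{cl}\label{cl1}
For $s>0$ and $0<\varepsilon\leq1$, at most $C\varepsilon^{-q}$ balls $P\in\mathcal T$ satisfy $s\leq R(P)\leq es$ and $w(P)\geq\varepsilon$.
\end{cl}

For each such $P$, the ball $(P^\circ)^*$ lies in $B(y,Cs)$ and has radius between $\varepsilon s/C$ and $Cs$. By \eqref{vol} and \eqref{doub}, the set $f(P^\circ)\cap(P^\circ)^*$ takes up at least the fraction $\varepsilon^q/C$ of the measure of $B(y,Cs)$. These sets are pairwise disjoint because $f$ is injective. The claim follows.

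\medskip
Let $J\geq2$ be an integer, and put
$$\mathcal V=\{P\in\mathcal T:\,e^{-J}R(B)\leq R(P)\leq e^JR(B)\}.$$

\begin{cl}\label{cl2}
$\sum_{P\in\mathcal V}2^{-|P|}w(P)\leq C_2\log J$, where $C_2$ is independent of $J$.
\end{cl}

Let $\mathcal S\subset\mathcal T$ have at most $N$ elements, where $N\geq1$, and let $k=\lceil\log_2N\rceil$. Each of the first $k$ generations contributes at most $1$ to $\sum_{P\in\mathcal S}2^{-|P|}$. The remaining generations together contribute at most $N2^{-k}\leq1$. So this sum is at most $\log_2N+2$.

For $i\geq0$, let $\mathcal V_i$ consist of those $P\in\mathcal V$ with $2^{-i-1}<w(P)\leq2^{-i}$. By Claim \ref{cl1}, it has at most $CJ2^{iq}$ elements. Hence
$$\sum_{P\in\mathcal V}2^{-|P|}w(P)\leq\sum_{i=0}^\infty2^{-i}\big(\log_2(CJ)+iq+2\big)\leq C_2\log J,$$
which proves the claim.

\medskip
Now fix $J$ so that $C_1C_2\log J\leq J$. A random infinite branch of $\mathcal T$, obtained by choosing each child with probability $1/2$, contains $P$ with probability $2^{-|P|}$. By Claim \ref{cl2}, there is a branch $B=P_0\supset P_1\supset\cdots$ with
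$$\sum_{k:\,P_k\in\mathcal V}w(P_k)\leq C_2\log J .$$
If $P_0,\dots,P_k\in\mathcal V$, then \eqref{step} gives
$$\Big|\log\frac{R(P_{k+1})}{R(B)}\Big|\leq C_1\sum_{j=0}^kw(P_j)\leq J,$$
so that $P_{k+1}\in\mathcal V$. Thus the whole branch lies in $\mathcal V$.

The balls $P_k$ shrink to a point $z\in\gamma$, and so the sets $f(P_k)$ shrink to $f(z)$. By \eqref{star}, the ball $P_k^*$ meets $f(P_k)$, and $\rho(P_k)\leq2\diam f(P_k)$. Hence $R(P_k)\to|f(z)-y|$, and the lemma holds with $C=e^J$.
\end{proof}

\subsection{The proof of Theorem \ref{thm1}}
Since $Y$ is $LLC_1$, both spaces are connected. They are either both compact or both unbounded.

\subsubsection{$(1)\Longrightarrow(2)$}
Let $B=B(x,r)$ be a ball in $X$. The next two claims show that $f(B)$ is comparable to $B^*$.

\begin{cl}\label{cl3}
If $a\notin B$, then $\rho(B)\leq C|f(x)-f(a)|$.
\end{cl}

By $LLC_1$, the points $f(x)$ and $f(a)$ lie in a continuum $\gamma'$ contained in $B(f(x),2b|f(x)-f(a)|)$. Lemma \ref{lem3}, with $\gamma=f^{-1}(\gamma')$ and $y=f(x)$, gives $z\in\gamma$ such that
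$$\rho(B)\leq R_y(B)\leq C|f(z)-f(x)|\leq2bC|f(x)-f(a)|.$$

\begin{cl}\label{cl4}
$f(B)\subset CB^*$.
\end{cl}

Let $a\in B$, and put $y=c(B)$, $s=|f(a)-y|$ and $B'=B(a,r)$. We must show that $s\leq C\rho(B)$, and may assume that $s>0$. Both $B$ and $B'$ lie in $2B$ and have measure comparable to $\mu(2B)$. So Lemma \ref{lem2}(1) gives
$$R_y(B')\leq CR_y(B)=C\rho(B).$$
Put $\tau=1$ if $Y$ is unbounded. If $Y$ is bounded, then \eqref{tau} forces $\tau\leq1$.

Suppose first that some $a'\notin B'$ satisfies $|f(a')-y|\geq\tau s$. By $LLC_2$, the points $f(a)$ and $f(a')$ lie in a continuum $\gamma'$ outside $B(y,\tau s/b)$. Lemma \ref{lem3}, applied to $B'$ and $f^{-1}(\gamma')$, yields $\tau s/b\leq CR_y(B')\leq C\rho(B)$, as required.

Such a point $a'$ exists if $Y$ is unbounded, because $f(B')$ is bounded. By \eqref{tau}, it also exists if $Y$ is bounded and $\mu(B')\leq\mu(X)/2$. In the remaining case $\mu(X)\leq C\mu(B)$. Regarding $X$ as a ball, we then obtain from \eqref{tau}, \eqref{star} and Lemma \ref{lem2}(1) that
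$$\tau s\leq\tau\diam Y\leq\rho(X)\leq C\rho(B).$$
This proves Claim \ref{cl4}.

\medskip
Suppose now that $|x-a|\leq|x-a'|=r$, where $r>0$. Then $a\in2B$ and $a'\notin B$. Claim \ref{cl4}, Lemma \ref{lem2}(1) and Claim \ref{cl3} give
$$|f(x)-f(a)|\leq C\rho(2B)\leq C\rho(B)\leq C|f(x)-f(a')|.$$
Thus $f$ is weakly quasisymmetric, and by Theorem \ref{ThmC} it is quasisymmetric. Finally, let $F\subset B$ be a Borel set. By Claim \ref{cl4}, we have $f(F)\subset CB^*$ and $\nu(f(B))\leq C\nu(B^*)$. So \eqref{Ainf} follows from Lemma \ref{lem2}(2) with $E=f(F)$.

\subsubsection{$(2)\Longrightarrow(1)$}
This direction is standard. By \eqref{Ainf}, preimages of null sets are null. For $B=B(x,r)$, let $s=\sup_{a\in B}|f(a)-f(x)|$ and $B'=B(f(x),2s)$. By quasisymmetry,
$$B(f(x),s/\eta(1))\subset f(B)\subset B',$$
whence $\nu(B')\leq C\nu(f(B))$. If $\|u\|_*\leq1$, then \eqref{Ainf} and Theorem \ref{ThmD} give
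$$\mu(B\cap\{|u\circ f-u_{B'}|>t\})\leq Ce^{-\alpha t/C}\mu(B).$$
Integration in $t$ shows that $\|u\circ f\|_*\leq C$. \qed

\subsection{The proof of Corollary \ref{cor1}}
With its Carnot--Carath\'eodory metric and Haar measure, $X$ is a complete Ahlfors regular Loewner space of dimension greater than $1$. Such a space is $LLC$ \cite[Theorem 3.13]{HK}; for $\IR^n$ this is obvious. By Theorem \ref{thm1}, a homeomorphism of $X$ which is a BMO-map is quasisymmetric, and hence quasiconformal. Conversely, quasiconformal homeomorphisms of $X$ are BMO-maps \cite{Re,KMS}, and their inverses are quasiconformal \cite{HK}. \qed

\section{The regularity of measurable BMO-maps}\label{sec-4}

In this section, $f$ and $D$ are as in Theorem \ref{thm2}, and $C$ depends only on $n$ and $M$. Let $\pi:\,\IR^n\to\IS^n$ be the inverse stereographic projection, so that
\begin{equation}\label{chord}
|\pi(y)-\pi(y')|=\frac{2|y-y'|}{\sqrt{1+|y|^2}\sqrt{1+|y'|^2}},
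\end{equation}
and put $g=\pi\circ f$. Choose a Borel set $D_0$ of full measure in $D$ on which $f$ is Borel and injective. Injective Borel maps take Borel sets to Borel sets. Therefore
$$\sigma(F)=\mathcal H^n(g(F\cap D_0))$$
is a finite Borel measure on $D$. Here the disjointness of the image volumes gives Sobolev regularity.

\begin{lem}\label{lem4}
The mapping $g$ belongs to $W^{1,n}_{\rm loc}(D,\IS^n)$. Almost everywhere, $J_g\neq0$ and $|Dg|^n\leq C|J_g|$.
\end{lem}

\begin{proof}
For an admissible ball $B$, choose $y_B\in\partial B^*$ with $|y_B|=R_0(B)$, and put
$$\delta(B)=\frac{\rho(B)}{1+R_0(B)^2}.$$
By Lemma \ref{lem2}(2), the set $f(B\cap D_0)\cap B^*$ has volume at least $\rho(B)^n/C$. On $B^*$, the Jacobian of $\pi$ has absolute value at least $(1+R_0(B)^2)^{-n}$. Hence
\begin{equation}\label{sphvol}
\delta(B)^n\leq C\sigma(B).
\end{equation}

Let $V\subset D$ be open, and let $U$ be an open set with compact closure in $V$. For $\varepsilon>0$, consider the balls $B_j=B(\varepsilon j,n\varepsilon)$, $j\in\mathbb Z^n$, and a smooth partition of unity $(\psi_j)$ subordinate to them with $|\nabla\psi_j|\leq C/\varepsilon$. We take $\varepsilon$ so small that $15B_j\subset V$ whenever $B_j$ meets $U$. On $U$, define
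$$g_\varepsilon=\sum_j\psi_j\,\pi(y_{B_j}).$$
If two of the balls meeting $U$, say $B_j$ and $B_k$, intersect, then both lie in $3B_j$. So Lemma \ref{lem2}(1) and \eqref{chord} give $|\pi(y_{B_k})-\pi(y_{B_j})|\leq C\delta(B_j)$. It follows that $|Dg_\varepsilon|\leq C\delta(B_j)/\varepsilon$ on $U\cap B_j$. The balls have bounded overlap, and so \eqref{sphvol} yields
$$\int_U|Dg_\varepsilon|^n\,dx\leq C\sum_{B_j\cap U\neq\emptyset}\delta(B_j)^n\leq C\sigma(V).$$

Let $x$ be a point of approximate continuity of $f$. As balls $B$ containing $x$ shrink to $x$, the measures $\omega_B$ concentrate at $f(x)$. By \eqref{star}, this implies $\rho(B)\to0$ and $c(B)\to f(x)$. Thus $g_\varepsilon\to g$ boundedly almost everywhere in $U$. By weak compactness, $g\in W^{1,n}(U)$ and $\int_U|Dg|^n\leq C\sigma(V)$. Exhausting $V$ and using the outer regularity of $\sigma$, we obtain
$$\int_F|Dg|^n\,dx\leq C\sigma(F)$$
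for every Borel set $F\subset D$. For $F\subset D_0\cap D_1$, Theorem \ref{ThmE} gives $\sigma(F)=\int_F|J_g|$. This proves the distortion inequality. It also shows that the image of $\{J_g=0\}\cap D_0\cap D_1$ is null. Since preimages of null sets are null, $J_g\neq0$ almost everywhere.
\end{proof}

From now on we replace $D_0$ by $D_0\cap D_1$, so that $d\sigma=|J_g|\,dx$. For a ball $B$ with $\overline B\subset D$, define $N_B:\,\IS^n\to\{-1,0,1\}$ by
$$N_B(g(x))=\operatorname{sign}J_g(x)\quad\mbox{for } x\in B\cap D_0,$$
and $N_B=0$ elsewhere. Then $\int|N_B|\,d\mathcal H^n=\sigma(B)$. For each $x\in D$ and almost every $r<\operatorname{dist}(x,\partial D)$, the ball $B=B(x,r)$ satisfies
\begin{equation}\label{stokes}
\int_{\IS^n}N_B\,d\xi=\int_Bg^*d\xi=\int_{\partial B}g^*\xi
\end{equation}
for all smooth $(n-1)$-forms $\xi$ on $\IS^n$. The first equality follows from Theorem \ref{ThmE}. For the second, extend $\xi$ to $\IR^{n+1}$ and apply Stokes' theorem to mollifications of $g$. Along a subsequence these converge in $W^{1,n}$ both on $B$ and on $\partial B$, for almost every $r$.

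The next proof is Morrey's isoperimetric argument. Injectivity allows us to use it before we know that $J_g$ has one sign.

\begin{lem}\label{lem5}
The mapping $g$ has a continuous representative.
\end{lem}

\begin{proof}
Fix a compact subset of $D$. There is $r_0>0$ such that for each of its points $x$, the closure of $B(x,r_0)$ lies in $D$ and $\sigma(B(x,r_0))\leq\mathcal H^n(\IS^n)/2$. Let $B=B(x,r)$, $r<r_0$, satisfy \eqref{stokes}. Then $N_B$ has bounded variation, with total variation at most $C\int_{\partial B}|Dg|^{n-1}$, and it vanishes on at least half of the sphere. The Sobolev--Poincar\'e inequality on $\IS^n$ and H\"older's inequality give
$$\sigma(B)=\int_{\IS^n}|N_B|^{\frac n{n-1}}\leq C\Big(\int_{\partial B}|Dg|^{n-1}\Big)^{\frac n{n-1}}\leq Cr\int_{\partial B}|Dg|^n.$$
By Lemma \ref{lem4}, the absolutely continuous function $I(r)=\int_{B(x,r)}|Dg|^n$ therefore satisfies $I(r)\leq CrI'(r)$ for almost every $r<r_0$, and $I(r_0)\leq C$. Thus $I(r)\leq C(r/r_0)^{1/C}$. By Morrey's Dirichlet growth lemma, $g$ has a locally H\"older continuous representative.
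\end{proof}

\subsection{The proof of Theorem \ref{thm2}}
We now write $g$ for the continuous representative, and remove from $D_0$ a null set containing the points where it differs from $\pi\circ f$.

\begin{cl}\label{cl5}
Each $x\in D$ has a neighborhood in which $J_g$ has one sign almost everywhere.
\end{cl}

Let $p=g(x)$. Since $n\geq2$, there are smooth functions $u_k:\,\IS^n\to[0,1]$ such that $u_k=1$ near $p$, $u_k\to0$ on $\IS^n\setminus\{p\}$ and $\int|\nabla u_k|^n\to0$. Lemma \ref{lem4} and Theorem \ref{ThmE} give
$$\int_D|\nabla(u_k\circ g)|^n\,dx\leq C\int_{\IS^n}|\nabla u_k|^n\,d\mathcal H^n\to0.$$
Moreover, $u_k\circ g\to0$ almost everywhere, and $u_k\circ g=1$ near $g^{-1}(p)$. So $g^{-1}(p)$ has zero $n$-capacity, and hence Hausdorff dimension zero \cite[Chapter 2]{HKM}. In particular, it misses almost every sphere centered at $x$.

Choose $B=B(x,r)$ satisfying \eqref{stokes} with $p\notin g(\partial B)$, and an open spherical cap $W$ about $p$ which is disjoint from $g(\partial B)$. Then $\int N_B\,d\xi=0$ for all $\xi$ supported in $W$, so $N_B$ is constant almost everywhere in $W$. Preimages of null sets are null. Therefore $\operatorname{sign}J_g$ is constant almost everywhere in $B\cap g^{-1}(W)$, and by Lemma \ref{lem4} the constant is not zero. This proves the claim.

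\medskip
Since $D$ is connected, $J_g$ has one sign almost everywhere in $D$. After composing $g$ with a reflection if necessary, we have $|Dg|^n\leq CJ_g$ almost everywhere. By Theorem \ref{ThmF}, $g$ is open and $g(D\setminus D_0)$ is null. If two distinct points had the same image, then the images of two disjoint neighborhoods of them would share an open set. Almost every point of that set would have two preimages in $D_0$, which is impossible. Hence $g$ is an embedding, and it is quasiconformal by the analytic definition, with dilatation depending only on $n$ and $M$. As $\pi$ is conformal, the theorem follows. \qed

\begin{thebibliography}{99}

\bibitem{As} K. Astala, A remark on quasi-conformal mappings and BMO-functions, {\it Michigan Math. J.} {\bf 30} (1983), 209--212.

\bibitem{BB} A. Bj\"orn and J. Bj\"orn, {\it Nonlinear potential theory on metric spaces}, European Mathematical Society, Z\"urich, 2011.

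\bibitem{BP} M. Bourdon and H. Pajot, Cohomologie $\ell_p$ et espaces de Besov, {\it J. Reine Angew. Math.} {\bf 558} (2003), 85--108.

\bibitem{CR} R. R. Coifman and R. Rochberg, Another characterization of BMO, {\it Proc. Amer. Math. Soc.} {\bf 79} (1980), 249--254.

\bibitem{Go} Y. Gotoh, On composition operators which preserve BMO, {\it Pacific J. Math.} {\bf 201} (2001), 289--307.

\bibitem{Ha} P. Haj\l asz, Change of variables formula under minimal assumptions, {\it Colloq. Math.} {\bf 64} (1993), 93--101.

\bibitem{He} J. Heinonen, {\it Lectures on analysis on metric spaces}, Springer, New York, 2001.

\bibitem{HKM} J. Heinonen, T. Kilpel\"ainen and O. Martio, {\it Nonlinear potential theory of degenerate elliptic equations}, Oxford University Press, 1993.

\bibitem{HK} J. Heinonen and P. Koskela, Quasiconformal maps in metric spaces with controlled geometry, {\it Acta Math.} {\bf 181} (1998), 1--61.

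\bibitem{HPRW} M. Huang, S. Ponnusamy, A. Rasila and X. Wang, On quasisymmetry of quasiconformal mappings and its applications, arXiv preprint, July 2012.

\bibitem{Jo} P. W. Jones, Homeomorphisms of the line which preserve BMO, {\it Ark. Mat.} {\bf 21} (1983), 229--231.

\bibitem{KKMS} J. Kinnunen, R. Korte, N. Marola and N. Shanmugalingam, A characterization of BMO self-maps of a metric measure space, {\it Collect. Math.} {\bf 66} (2015), 405--421.

\bibitem{KMS} R. Korte, N. Marola and O. Saari, Homeomorphisms of the Heisenberg group preserving BMO, {\it Arch. Math. (Basel)} {\bf 106} (2016), 175--182.

\bibitem{Re} H. M. Reimann, Functions of bounded mean oscillation and quasiconformal mappings, {\it Comment. Math. Helv.} {\bf 49} (1974), 260--276.

\bibitem{RR} H. M. Reimann and T. Rychener, {\it Funktionen beschr\"ankter mittlerer Oszillation}, Lecture Notes in Math. 487, Springer, Berlin, 1975.

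\bibitem{Ri} S. Rickman, {\it Quasiregular mappings}, Springer, Berlin, 1993.

\bibitem{TV} P. Tukia and J. V\"ais\"al\"a, Quasisymmetric embeddings of metric spaces, {\it Ann. Acad. Sci. Fenn. Ser. A I Math.} {\bf 5} (1980), 97--114.

\end{thebibliography}

\end{document}
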